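\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\de}{\partial}
\renewcommand{\d}{\,{\mathrm d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\begin{document}
\title{The optimal H\"older exponent for vector-valued minimizers of uniformly convex integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We determine the best H\"older exponent for vector-valued minimizers of uniformly convex
integrals $\int F(Du)$, with no restriction on the number of components. It is an explicit
algebraic function of the dimension $n\ge2$ and the ellipticity ratio. This gives the sharp
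form of Morrey's theorem in the plane and of Campanato's theorem in dimensions three and four.
For $n\ge5$ it gives the exact ellipticity ratio at which minimizers cease to be continuous.
The main tool is a monotonicity formula derived from a sharp Wirtinger type inequality on spheres.
\end{abstract}
\begin{description}
\item {\textsc{Key Words:}} nonlinear elliptic system, uniformly convex integral,
H\"older regularity, singular minimizer
\item {\textsc{MSC 2020 Subject Classification:}} 35J47, 35B65, 49N60
\end{description}

\section{Introduction}
We consider local minimizers $u\in H^1_\loc(\Omega,\R^N)$ of $\int F(Du)\d x$ on an open set
$\Omega\subset\R^n$, $n\ge2$. The integrand $F:\R^{N\times n}\to\R$ is of class $C^{1,1}$ and satisfies
\begin{equation}\label{convex}
\lambda I\le D^2F\le\Lambda I\quad\text{a.e.},\qquad L=\Lambda/\lambda>1 .
\end{equation}
With $S(\xi)=2DF(\xi)/(\lambda+\Lambda)-\xi$, the minimizers are exactly the weak solutions of
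\begin{equation}\label{system}
\div\big(Du+S(Du)\big)=0\qquad\text{in }\Omega,
\end{equation}
and $S$ satisfies
\begin{equation}\label{lip}
|S(\xi)-S(\xi')|\le k|\xi-\xi'|,\qquad k=\frac{L-1}{L+1}.
\end{equation}
Our regularity results hold for every $S$ satisfying \eqref{lip}, whether or not it is a gradient.

For $N=1$, the theorem of De Giorgi and Nash says that $Du$ is H\"older continuous. For systems
this is false, as Ne\v cas \cite{Ne} discovered, and the regularity of $u$ depends on $n$ and $L$.
The following statement summarizes the earlier results closest to ours.

\begin{Theorem}[\cite{Mo,PS,HZ,Ca,Ko,SY}]\label{thm:known}
Let $u$ be a weak solution to \eqref{system}--\eqref{lip}.
\begin{itemize}
\item[(i)] (Morrey; Piccinini and Spagnolo.) If $n=2$, then $u\in C^{1,\alpha}_\loc$ with $\alpha=L^{-1/2}$.
\item[(ii)] (Huang and Zhu.) If $n=2$ and $N=1$, then $u\in C^{1,\alpha}_\loc$ with
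$\alpha=3/(2\sqrt L+1)$. This is optimal in the class \eqref{lip}.
\item[(iii)] (Campanato.) If $n=3$ or $4$, then $u\in C^{0,s}_\loc$ for some $s>2-n/2$.
\item[(iv)] (Koshelev.) If $k^2\big(1+(n-2)^2/(n-1)\big)<1$, then $u\in C^{1,\alpha}_\loc$ for some $\alpha>0$.
\item[(v)] (\v Sver\'ak and Yan.) For suitable $N$, $L$ and smooth $F$, minimizers may fail to be
Lipschitz if $n\ge3$, and may be unbounded if $n\ge5$.
\end{itemize}
\end{Theorem}

Statement (ii) proves a conjecture of Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK}.
The exponent in (i) is what the argument of \cite{PS} gives for the linear system solved by each
partial derivative of $u$. The estimates (iii) and (iv) also come from that linear system. None of
them uses the fact that the different partial derivatives belong to the same map. To our knowledge,
for $N>1$ the best H\"older exponent has not been determined in any dimension, and for $n\ge5$ it
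has not been known for which $L$ minimizers must be continuous. We answer both questions when $N$
is unrestricted.

To define the exponent, set
\[
\nu_l=l(l+n-2),\qquad H=\frac{\sqrt{1-k^2}}{k}=\frac{2\sqrt L}{L-1}.
\]
For $l\ge1$, let $b_l\in(0,1)$ be the solution of
\begin{equation}\label{bl}
\frac1{b_l}-b_l=\frac{2l+n-2}{\sqrt{\nu_l}}\,H .
\end{equation}
For $1-n/2\le\gamma\le1$ and $l\ge2$, put
\begin{gather}
\label{mu}
\mu(\gamma)=\frac{2nb_1^2}{(n+\gamma)^2-b_1^2\gamma^2},\qquad z(\gamma)=\gamma^2\mu(\gamma),\\
\label{psi}
\psi_l(\gamma)=\frac{\nu_{l+1}+z(\gamma)}{\nu_{l-1}+z(\gamma)}
\left(\frac{l-1-\gamma}{l+n-1+\gamma}\right)^2,\qquad
\psi=\min\left\{\frac{\psi_2}{b_2^2},\frac{\psi_3}{b_3^2}\right\}.
\end{gather}
Let $\gamma_n=\max\{-1,1-n/2\}$. By Lemma~\ref{lem:psi} below, $\psi$ is strictly decreasing on
$[\gamma_n,1]$, with $\psi(1)=0$ and $\psi(1-n/2)>1$. For $n\ge5$, the same lemma shows that
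$\psi(-1)$ is a strictly decreasing function of $L$, which equals $1$ at exactly one value $L=L_n$.
For $n\le4$ we set $L_n=\infty$. Hence for $L\le L_n$ there is a unique
\begin{equation}\label{alpha}
\alpha=\alpha(n,L)\in[\gamma_n,1)\qquad\text{such that}\qquad\psi(\alpha)=1,
\end{equation}
and $\alpha>1-n/2$. Each equation $\psi_l(\gamma)=b_l^2$ is a quartic in $\gamma$.

\begin{Theorem}[Main result]\label{thm:main}
Let $n\ge2$, $N\ge1$ and $1<L\le L_n$. Let $u$ be a weak solution to \eqref{system}--\eqref{lip},
and let $\alpha$ be given by \eqref{alpha}. If $\overline{B_R(x_0)}\subset\Omega$ and $0<r\le R$, then
\begin{equation}\label{decay}
\int_{B_r(x_0)}|D^2u|^2\d x\le C(n,L)\left(\frac rR\right)^{n-2+2\alpha}\int_{B_R(x_0)}|D^2u|^2\d x .
\end{equation}
Consequently $u\in C^{1,\alpha}_\loc$ if $\alpha>0$, and $u\in C^{0,1+\alpha}_\loc$ if $-1<\alpha<0$.
If $\alpha=0$ then $Du\in BMO_\loc$, and if $\alpha=-1$ then $u\in BMO_\loc$.
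\end{Theorem}

The exponent cannot be improved for any $n$ or $L$, even among minimizers. Let
$\mathbf Y_j:\Sph\to\R^{N_j}$ be a map whose components form an orthonormal basis of the spherical
harmonics of degree $j$.

\begin{Example}[Sharpness]\label{ex:sharp}
Let $n\ge2$, $L>1$ and $l\in\{2,3\}$, and let $\gamma\in(1-n/2,1)$ satisfy $\psi_l(\gamma)=b_l^2$.
Then there are constants $c_l,c_1>0$ such that
\begin{equation}\label{uex}
u(x)=|x|^{1+\gamma}\big(c_l\mathbf Y_l(x/|x|),\ c_1\mathbf Y_1(x/|x|)\big)\in\R^{N_l+n}
\end{equation}
is a local minimizer for some $F$ satisfying \eqref{convex}. If $\gamma<0$ and $L'>L$, then near
the origin $u$ is also a local minimizer for some $F\in C^\infty$ with ellipticity ratio at most $L'$.
\end{Example}

We single out two consequences.

\begin{Corollary}[The threshold for continuity]\label{cor:cont}
Let $n\ge5$. If $L<L_n$, every minimizer is locally H\"older continuous. If $L=L_n$, there is a
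bounded discontinuous minimizer. If $L>L_n$, there is a smooth integrand with an unbounded minimizer.
\end{Corollary}

Numerically, $L_5\approx120.4$.

\begin{Corollary}[The plane]\label{cor:plane}
Let $n=2$, $N\ge4$ and $b=(\sqrt L-1)/(\sqrt L+1)$. The optimal H\"older exponent for the gradient
of a minimizer is the root $\alpha\in(0,1)$ of
\[
b^2(3+\alpha)^2\big[(2+\alpha)^2+3b^2\alpha^2\big]=(1-\alpha)^2\big[9(2+\alpha)^2-5b^2\alpha^2\big].
\]
It is strictly smaller than $3/(2\sqrt L+1)$, so Theorem~\ref{thm:known}--(ii) does not extend to systems.
\end{Corollary}

For $L=4$ this root is $0.5963$ to four decimals, while statements (i) and (ii) give $0.5$ and $0.6$.
For $n\le4$ and $L\to\infty$ we have
\begin{equation}\label{asympt}
1+\alpha=2-\frac n2+\frac{\kappa_n+o(1)}{\sqrt L},\qquad
\kappa_2=\frac32,\quad\kappa_3\approx3.089,\quad\kappa_4\approx5.274 .
\end{equation}
The minimum in \eqref{psi} is attained at $l=2$ whenever $\alpha\ge0$. For $n=4$ and large $L$ it is
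attained only at $l=3$, so both degrees are needed. We do not determine the best exponent for a
fixed small $N$, nor the worst rate of blow-up when $L>L_n$.

Our method comes from Piccinini and Spagnolo \cite{PS} and Ricciardi \cite{Ri}. There a sharp
Wirtinger inequality on circles makes a rescaled boundary flux monotone. In \cite{Ri}, an extra
algebraic condition on the coefficients allows the energy to be split in the polar frame so that
a weighted inequality applies without loss. Here the extra information is that \eqref{lip} controls
the radial and the tangential derivatives of $Du$ separately. We may therefore weight them
differently, and \eqref{mu} is the weight for which nothing is lost.

We also use ideas from other work. The iteration in a weighted space is Koshelev's \cite{Ko}.
A mode by mode analysis with a boundary flux at the critical exponent appears in \cite{HZ}, for
$n=2$ and $N=1$. Singular minimizers built from harmonics of degree two are due to \cite{HLN,SY}.
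The extremals \eqref{uex} differ from these in that they couple two different degrees.

Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}. Example~\ref{ex:sharp}, the
corollaries and \eqref{asympt} are verified in the Appendix.

\subsubsection*{Notation}
We write $x=e^t\omega$ with $\omega\in\Sph$. A prime on a function of $t$ denotes $\de_t$. The
tangential gradient is $\nabla_\omega$, and $\d\omega$ is the normalized measure on $\Sph$. For a
vector or matrix field $V$ and $\mu>0$ we set
\[
[V]_\mu^2(t)=\int_{\Sph}\big(|\nabla_\omega V|^2+\mu|\de_tV|^2\big)\d\omega ,
\]
where Cartesian components are differentiated. Thus
\[
\int_{B_r}|\nabla V|^2\d x=|\Sph|\int_{-\infty}^{\log r}e^{(n-2)t}[V]_1^2\d t .
\]
For a degree $l\ge1$ and a real number $\gamma$ we abbreviate
\begin{gather*}
l'=l+n-2,\qquad d=l+l',\qquad\nu=\nu_l=ll',\qquad\rho=\nu-n+1,\\
p=l+n-1+\gamma,\qquad q=l-1-\gamma .
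\end{gather*}
Then $\nu_{l\pm1}=\nu+1\pm d$, $d^2=4\nu+(n-2)^2$, $p+q=d$ and $pq=\rho-\gamma(n+\gamma)$.
Positive constants $c,C$ depend only on $n$ and $L$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
The central step is an inequality on spheres between a gradient and a divergence free field.
It involves no equation linking the two.

\begin{Lemma}[Sharp Wirtinger type inequality]\label{lem:wirt}
There are $\eta,c_0,C>0$ with $\alpha-\eta>1-n/2$, and a smooth positive function
$\gamma\mapsto\mu_\gamma$ on $I=[\alpha-\eta,\alpha]$, all depending only on $n$ and $L$, with the
following property. Let $0<R\le\infty$, $u\in H^2_\loc(B_R,\R^N)$ and
$\sigma\in H^1_\loc(B_R,\R^{N\times n})$, with $\div\sigma=0$. Then there is a function
$\Phi(\gamma,t)$ such that, for a.e.\ $t<\log R$ and all $\gamma\in I$,
\begin{gather}
\label{wirt}
\de_t\Phi-2\gamma\Phi\ \ge\ c_0(\alpha-\gamma)[Du]_1^2+k^2[Du]_{\mu_\gamma}^2-[\sigma-Du]_{\mu_\gamma}^2,\\
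\label{flux}
|\Phi|+|\de_\gamma\Phi|\le C\big([Du]_1^2+[\sigma]_1^2\big).
\end{gather}
For every smooth $\gamma(t)$ with values in $I$, the function $\Phi(\gamma(t),t)$ is locally
absolutely continuous and obeys the chain rule.
\end{Lemma}

We first prove two elementary lemmas on the coefficients that will occur. For $\mu>0$ put
\[
z=\mu\gamma^2,\qquad\theta=2-\mu(n+2\gamma),\qquad\beta=n-2+2\gamma,
\]
and define two pairs $W=(W^-,W^+)$ and $U=(U^-,U^+)$ by
\begin{align*}
W^-&=\nu_{l-1}+\mu p^2,&W^+&=\nu_{l+1}+\mu q^2,\\
U^-&=(\nu_{l-1}+z)p^2,&U^+&=(\nu_{l+1}+z)q^2 .
\end{align*}
The pair $U$ is used only for $l\ge2$. For any pair $X=(X^-,X^+)$ of positive numbers, let
\[
K_l(X)=\frac{\sqrt\nu}{d}\,\frac{X^--X^+}{\sqrt{X^-X^+}} .
\]
This is a decreasing function of $X^+/X^-$. By \eqref{bl} it equals $H$ when $X^+/X^-=b_l^2$, and
$-H$ when $X^+/X^-=b_l^{-2}$. Expanding, we find $W^+-W^-=d\theta$ and
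$U^--U^+=d(\rho\beta-\theta\gamma^2)$. Therefore
\begin{equation}\label{K}
K_l(W)=-\frac{\sqrt\nu\,\theta}{\sqrt{W^-W^+}},\qquad
K_l(U)=\frac{\rho\beta-\theta\gamma^2}{pq\sqrt g},
\end{equation}
where
\begin{equation}\label{g}
g=\frac{(\nu_{l-1}+z)(\nu_{l+1}+z)}{\nu}=\nu-2(1-z)-\frac{m_0}{\nu},\qquad m_0=(n-2)^2-(1+z)^2 .
\end{equation}
The choice $\mu=\mu(\gamma)$ gives
\begin{equation}\label{choice}
W^+/W^-=b_1^{-2}\quad(l=1),\qquad U^+/U^-=\psi_l(\gamma)\quad(l\ge2).
\end{equation}
For this choice $0<\theta<2$. Hence $\mu<2/(n+2\gamma)\le1$ and $z\le\gamma^2$.

\begin{Lemma}\label{lem:psi}
For $l\ge2$ we have $\psi_l'<0$ on $[\gamma_n,1)$ and $\psi_l(1-n/2)\ge1$. If $n\ge5$, then
$\psi(-1)$ decreases continuously and strictly in $L$, from $+\infty$ to a limit less than $1$.
\end{Lemma}

\begin{proof}
We have
\[
(\log\psi_l)'=-2d\left(\frac{z'(\gamma)}{\nu g}+\frac1{pq}\right).
\]
For $\gamma\ge0$ this is negative because $z'\ge0$. Let $\gamma_n\le\gamma<0$. Write
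$z=2ny/(1-y)$ with $y=b_1^2\gamma^2/(n+\gamma)^2$. This shows that $|z'|$ increases with $b_1$, so it
is bounded by its value for $b_1=1$:
\[
|z'|\le\frac{4|\gamma|(n+\gamma)}{(n+2\gamma)^2}\le|\gamma|(n+\gamma)\le n-1 .
\]
Also $pq=\rho+|\gamma|(n+\gamma)\le\nu$ and $g>\nu_{l-1}\ge n-1$. Thus $\psi_l'<0$ in this case too.

At $\gamma=1-n/2$ we have $\nu_{l+1}+\gamma^2=p^2$ and $\nu_{l-1}+\gamma^2=q^2$. Since
$z\le\gamma^2$, it follows that $\psi_l\ge1$.

As $L$ grows, each $b_l$ increases from $0$ to $1$. Then $z(-1)$ increases and $\psi_l(-1)$ decreases.
Finally, $\psi_2(-1)\le12(n+1)/(n^2(n-1))<1$ for $n\ge5$.
\end{proof}

\begin{Lemma}\label{lem:modes}
There are $\eta,c>0$ with $\alpha-\eta>1-n/2$, and a smooth positive function $\mu_\gamma$, such
that for $\gamma\in[\alpha-\eta,\alpha]$ and $\mu=\mu_\gamma$
\[
K_l(W)^2\le H^2-c(\alpha-\gamma)\quad(l\ge1),\qquad K_l(U)^2\le H^2-c(\alpha-\gamma)\quad(l\ge2).
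\]
\end{Lemma}

\begin{proof}
First take $\gamma=\alpha$ and $\mu=\mu(\alpha)$. By \eqref{alpha} and \eqref{choice},
\begin{equation}\label{critical}
K_1(W)=-H,\qquad\max\{K_2(U),K_3(U)\}=H .
\end{equation}
We show that all the other inequalities are strict.

\smallskip
\emph{(a) $|K_l(W)|<H$ for $l\ge2$.}
Expansion gives
\[
W^-W^+=\big((1+\mu)\nu+A_1\big)\big((1+\mu)\nu+A_2\big)-\nu\theta^2,
\]
where $A_1=n-1+\mu(1+\gamma)^2$ and $A_2=3-n+\mu(n-1+\gamma)^2$ do not depend on $l$.
The differences $A_i-n(1+\mu)$ are affine in $\mu$ and negative at $\mu=0$. At $\mu=2/(n+2\gamma)$
both equal $(2+2\gamma+2\gamma^2-3n)/(n+2\gamma)$, which is negative for $-1\le\gamma<1$.
So $A_1,A_2<n(1+\mu)$. Since $A_1>0$ and $\nu_1\nu_l\ge2n(n-1)\ge n^2$, we obtain
\[
\frac{W^-W^+}{\nu}\bigg|_{l}-\frac{W^-W^+}{\nu}\bigg|_{1}
=(\nu_l-\nu_1)\left((1+\mu)^2-\frac{A_1A_2}{\nu_1\nu_l}\right)>0 .
\]
By \eqref{K}, $|K_l(W)|<|K_1(W)|=H$.

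\smallskip
\emph{(b) If $\alpha\ge0$, then $K_l(U)$ is positive and strictly decreasing in $l\ge2$.}
We have
\[
\frac{\rho\beta-\theta\gamma^2}{pq}=\beta+\frac{\beta\gamma(n+\gamma)-\theta\gamma^2}{\rho-\gamma(n+\gamma)} .
\]
The last numerator is nonnegative, because $\beta\ge2\gamma$ and $\theta<2$. So this expression is
positive and nonincreasing in $l$. By \eqref{g}, $g$ is strictly increasing for $\nu\ge4$, since
$m_0\ge-4$. The claim follows from \eqref{K}.

\smallskip
\emph{(c) If $\alpha<0$, then $K_l(U)>-H$ for $l\ge2$.}
Here $p,q\ge|\gamma|$, so $U^\pm\ge\gamma^2W^\pm$. Using (a),
\[
-K_l(U)\le\frac{\sqrt\nu\,\theta\gamma^2}{\sqrt{U^-U^+}}\le|K_l(W)|<H .
\]

\emph{(d) If $\alpha<0$, then $K_l(U)<H$ for $l\ge4$.}
Now $n\ge3$. Put $m=|\gamma|(n+\gamma)\le n-1$ and $\theta_0=\theta\gamma^2/H$. By \eqref{K}, the
inequality $K_l(U)\le H$ is equivalent to $\beta\le H\Theta(\nu_l)$, where
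\[
\Theta(\nu)=\frac{(\rho+m)\sqrt g+\theta_0}{\rho} .
\]
The same holds with strict inequalities. Regard $\rho$ and $g$ as functions of a real variable
$\nu$. By \eqref{critical}, it suffices to show that $\Theta'>0$ for $\nu\ge\nu_3=3(n+1)$.

For $l=1$ we have $W^-<W^+=2n+z\le2n+1$. Thus $K_1(W)=-H$ gives $\theta_0\le(2n+1)/\sqrt{n-1}$.
Next, $z\le1$ if $n\ge4$, and $z\le1/4$ if $n=3$. In both cases \eqref{g} gives $g\le\nu$ and
$g'\ge1-\nu^{-2}$. Using also $\rho+m\le\nu$ and $\rho\ge2n+4$, we get
\begin{align*}
2\rho^2\sqrt g\,\Theta'&=\rho(\rho+m)g'-2mg-2\theta_0\sqrt g\\
&\ge\rho(\rho+m)-1-2m\nu-2\theta_0\sqrt\nu\\
&\ge\nu(\rho-2n+2)-1-2\theta_0\sqrt\nu\ \ge\ 5\nu-2\theta_0\sqrt\nu .
\end{align*}
In the third line we used that the second line is decreasing in $m$. The last expression is
positive, because $75(n^2-1)>4(2n+1)^2$.

\smallskip
Now let $\gamma<\alpha$ be close to $\alpha$, and set $\mu_\gamma=\mu(\gamma)+\delta(\alpha-\gamma)$.
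Suppose $l\in\{2,3\}$ and $K_l(U)=H$ at $\alpha$. By Lemma~\ref{lem:psi},
$\psi_l(\gamma)\ge b_l^2+c(\alpha-\gamma)$. Replacing $\mu(\gamma)$ by $\mu_\gamma$ changes $U^+/U^-$
by at most $C\delta(\alpha-\gamma)$. We fix $\delta>0$ so small that
\[
b_l^2+\tfrac c2(\alpha-\gamma)\le U^+/U^-<1
\]
for $\gamma$ near $\alpha$. For $l=1$, the ratio $W^+/W^-=(2n/\mu+\gamma^2)/(n+\gamma)^2$ has
negative derivative in $\mu$. So \eqref{choice} gives
\[
1<W^+/W^-\le b_1^{-2}-c\delta(\alpha-\gamma).
\]
This proves the required bounds in the cases where equality holds at $\alpha$. In all other cases
the inequality is strict at $\alpha$. Moreover $K_l(U)$ and $K_l(W)$ are $O(1/l)$ uniformly near
$\alpha$, so only finitely many cases matter. They persist for small $\eta$ by continuity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wirt}]
Take $\eta$ and $\mu=\mu_\gamma$ from Lemma~\ref{lem:modes}. By summing over components we may
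assume $N=1$.

Let $Y$ run through a real orthonormal basis of spherical harmonics. For $Y$ of degree $l\ge1$, put
\[
V^-=lY\omega+\nabla_\omega Y,\qquad V^+=-l'Y\omega+\nabla_\omega Y .
\]
These are the restrictions to $\Sph$ of the gradients of the harmonic functions $|x|^lY$ and
$|x|^{-l'}Y$. Hence the Cartesian components of $V^\pm$ are spherical harmonics of degree $l\pm1$.
The fields $V^\pm$ and $\omega$ are mutually orthogonal in $L^2(\Sph,\R^n)$, and
\[
\int|V^-|^2\d\omega=ld,\qquad\int|V^+|^2\d\omega=l'd .
\]
Their orthogonal complement consists of the tangential divergence free fields. Since they are
eigenfunctions of the componentwise Laplace--Beltrami operator, $[\,\cdot\,]^2_\mu$ splits along
this decomposition.

Write
\[
u=e^t\sum v(t)Y,\qquad\sigma=\sum\big(a(t)Y\omega+\tilde a(t)\nabla_\omega Y\big)+\sigma^\perp,
\]
with $\sigma^\perp$ in the complement. The condition $\div\sigma=0$ gives $a=0$ for $l=0$, and
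$\nu\tilde a=a'+(n-1)a$ for $l\ge1$. In particular $v,a\in H^2_\loc$. Let
\[
T^-f=f'+(l+n-1)f,\qquad T^+f=(l-1)f-f' .
\]
The parts of $Du$ and $\sigma$ that belong to a harmonic $Y$ of degree $l\ge1$ are, respectively,
\begin{equation}\label{parts}
\frac{(T^-v)V^-+(T^+v)V^+}{d}\qquad\text{and}\qquad
\frac1d\left(\frac{T^-a}{l}V^--\frac{T^+a}{l'}V^+\right).
\end{equation}
Note that $T^-f+T^+f=d\cdot f$. It follows that the contributions of $Y$ to $[Du]_1^2$ and to
$[\sigma]_1^2$ are comparable, uniformly in $l$, to $e(v)$ and $e(a)/l^2$, where
\[
e(f)=(f'')^2+l^2(f')^2+(l-1)^4f^2 .
\]

For $w=(v,a)$ define the quadratic forms
\[
M^-(w)=\frac1d\Big((1-k^2)lv^2-2va+\frac{a^2}l\Big),\quad
M^+(w)=\frac1d\Big((1-k^2)l'v^2+2va+\frac{a^2}{l'}\Big).
\]
By \eqref{parts}, the contribution of $Y$ to $[\sigma-Du]^2_\mu-k^2[Du]^2_\mu$ is
\[
J=\nu_{l-1}M^-(T^-w)+\mu M^-(T^-w')+\nu_{l+1}M^+(T^+w)+\mu M^+(T^+w').
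\]
Write $\dot w=w'-\gamma w$ and $\dot w'=w''-\gamma w'$. For any quadratic form $M$ and real $s$,
\[
M(\dot w+sw)=M(\dot w)+s^2M(w)+s(\de_t-2\gamma)M(w).
\]
We apply this to $T^-w=\dot w+pw$ and $-T^+w=\dot w-qw$, to the same identities for $w'$, and to
$w'=\dot w+\gamma w$. The result is
\begin{equation}\label{J}
J=\mathcal G-(\de_t-2\gamma)\Phi_Y,
\end{equation}
where for $l\ge2$
\begin{align*}
\mathcal G={}&\mu(M^-+M^+)(\dot w')+(W^-M^-+W^+M^+)(\dot w)+(U^-M^-+U^+M^+)(w),\\
-\Phi_Y={}&(\nu_{l-1}p+\mu\gamma p^2)M^-(w)+\mu pM^-(w')\\
&+(\mu\gamma q^2-\nu_{l+1}q)M^+(w)-\mu qM^+(w').
\end{align*}
For $l=1$ we have $\nu_0=0$ and $T^+w=-w'$, so $J$ involves only $w'$ and $w''$. In this case
\eqref{J} holds with
\begin{align*}
\mathcal G&=\mu(M^-+M^+)(\dot w')+(W^-M^-+W^+M^+)(w'),\\
-\Phi_Y&=\mu pM^-(w')-\mu qM^+(w').
\end{align*}

For a positive pair $X$, minimizing the quadratic polynomial in $a$ gives
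\begin{equation}\label{min}
\min_a\,(X^-M^-+X^+M^+)(v,a)=k^2\big(H^2-K_l(X)^2\big)\frac{d\,X^-X^+}{l'X^-+lX^+}\,v^2 .
\end{equation}
The fraction is at least $\min X^\pm$. We have $K_l(\mu,\mu)=0$ and $W^\pm\ge cl^2$, and also
$U^\pm\ge cl^4$ for $l\ge2$. Therefore Lemma~\ref{lem:modes} yields
\begin{equation}\label{G}
\mathcal G\ge c(\alpha-\gamma)\,e(v).
\end{equation}
Since $|M^\pm(w)|\le C(v^2+a^2/l^2)$, we also have
\[
|\Phi_Y|+|\de_\gamma\Phi_Y|+|\de_t\Phi_Y|\le C\big(e(v)+e(a)/l^2\big).
\]
So $\Phi=\sum_{l\ge1}\Phi_Y$ converges together with its first derivatives in $L^1_\loc$. This
gives \eqref{flux} and the chain rule.

It remains to account for $\sigma^\perp$ and for the part $u_0$ of $u$ of degree zero. Their
contribution to $[\sigma-Du]^2_\mu-k^2[Du]^2_\mu$ is $(1-k^2)[Du_0]^2_\mu+[\sigma^\perp]^2_\mu$.
Adding this to the sum of \eqref{J} over $Y$, and using \eqref{G}, we obtain \eqref{wirt}.
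\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $x_0=0$, $R=1$ and $S(0)=0$. By difference quotients, $u\in H^2_\loc$. The field
$\sigma=Du+S(Du)$ belongs to $H^1_\loc$ and is divergence free. By \eqref{lip},
$|\de_e(\sigma-Du)|\le k|\de_eDu|$ holds almost everywhere, simultaneously for all directions $e$.
Hence
\[
[\sigma-Du]_\mu\le k[Du]_\mu\qquad\text{for every }\mu>0 .
\]
With $E=[Du]_1^2$, Lemma~\ref{lem:wirt} gives
\begin{equation}\label{mono}
\de_t\Phi-2\gamma\Phi\ge c_0(\alpha-\gamma)E,\qquad|\Phi|+|\de_\gamma\Phi|\le CE .
\end{equation}
In particular $r^{-2\alpha}\Phi(\alpha,\log r)$ is nondecreasing in $r$. We must still control the
flux at the origin, and recover $E$ from it.

\smallskip
\emph{Step 1: weighted integrability.} Let $\gamma_0=\alpha-\eta$. We claim that
\begin{equation}\label{apriori}
\int_{-\infty}^0e^{-2\gamma_0t}E\d t<\infty .
\end{equation}
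For fields on $\R^n$ define
\[
\|V\|^2=\int_\R e^{-2\gamma_0t}[V]^2_{\mu_{\gamma_0}}\d t .
\]
This is comparable to $\int|x|^{2-n-2\gamma_0}|\nabla V|^2\d x$, and the exponent of the weight lies
in $(-n,0)$. Let $\Pi$ be the $L^2$ orthogonal projection onto gradients. It is a matrix of second
order Riesz transforms, so it commutes with derivatives. By Stein's theorem \cite{St}, such
operators are bounded on $L^2(|x|^s\d x)$ for $|s|<n$. Thus if $h\in H^1(\R^n)$ and $\|h\|<\infty$,
then $\|\Pi h\|<\infty$.

Apply Lemma~\ref{lem:wirt} to the gradient $\Pi h$ and the divergence free field $\Pi h-h$.
Multiply \eqref{wirt} by $e^{-2\gamma_0t}$ and integrate over $\R$. By \eqref{flux}, the boundary
terms vanish along suitable sequences. We obtain a constant $k_1>k$ such that
\[
k_1\|\Pi h\|\le\|h\| .
\]

Let $\zeta\in C_c^\infty(\Omega)$ equal $1$ on $B_1$, and put $\xi=D(\zeta u)$ and
$f=\Pi(\xi+S(\xi))$. Then $f\in H^1(\R^n)$ is a gradient and is divergence free in $B_1$. Hence it is
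smooth there, and $\|f\|<\infty$. The map $\xi'\mapsto f-\Pi S(\xi')$ is a contraction of $L^2$ with
fixed point $\xi$. Its iterates $\xi_j$, starting from $0$, lie in $H^1(\R^n)$ and satisfy
\[
\|\xi_{j+1}\|\le\|f\|+\frac k{k_1}\|\xi_j\| .
\]
So $\|\xi_j\|$ is bounded. By lower semicontinuity $\|\xi\|<\infty$, which proves \eqref{apriori}.

\smallskip
\emph{Step 2: the critical exponent.} Fix $t_0\le-2$. We let the exponent vary slowly, setting
\[
\gamma(t)=\alpha-\frac{\eta}{1+e^{\varepsilon(t-t_0)}},\qquad\Gamma(t)=\int_0^t\gamma,\qquad
\Psi(t)=e^{-2\Gamma(t)}\Phi(\gamma(t),t).
\]
Then $0\le\gamma'\le\varepsilon(\alpha-\gamma)$. By \eqref{mono}, we may fix
$\varepsilon=\varepsilon(n,L)>0$ so that
\[
\Psi'=e^{-2\Gamma}\big(\de_t\Phi-2\gamma\Phi+\gamma'\de_\gamma\Phi\big)
\ge\frac{c_0}2(\alpha-\gamma)e^{-2\Gamma}E\ge0 .
\]
As $t\to-\infty$, $\Gamma(t)-\gamma_0t$ stays bounded. So $\Psi$ is integrable at $-\infty$ by
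\eqref{apriori}, and being monotone it tends to $0$ there.

On $[t_0-1,0]$ we have $|\Gamma(t)-\alpha t|\le\eta(1+1/\varepsilon)$. For $t\le t_0$ we have
$\alpha-\gamma\ge\eta/2$. Therefore, for a.e.\ $T\in(-1,0)$,
\[
c\,e^{-2\alpha t_0}\int_{t_0-1}^{t_0}E\d t\le\Psi(T)\le CE(T).
\]
Averaging over $T$ and writing $r=e^{t_0}$, we find
\[
\int_{B_r\setminus B_{r/e}}|D^2u|^2\d x\le Cr^{n-2+2\alpha}\int_{B_1}|D^2u|^2\d x .
\]
Since $n-2+2\alpha>0$, summing over annuli gives \eqref{decay}.

By Poincar\'e's inequality, $Du$ belongs locally to the Campanato space $\mathcal L^{2,n+2\alpha}$.
This space is $C^{0,\alpha}$ for $\alpha>0$, $BMO$ for $\alpha=0$, and a Morrey space for $\alpha<0$.
In the last case, Morrey's lemma (for $\alpha>-1$) or Poincar\'e's inequality (for $\alpha=-1$)
gives the assertion on $u$; see \cite{Gi}.
\end{proof}

\section*{Appendix}
We use the following extension theorem of Wells \cite{We}, in the explicit form due to Azagra,
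Le Gruyer and Mudarra \cite{ALM}. Let $\Sigma$ be a subset of a Euclidean space, and let $G$ and $S$
be a scalar and a vector function on $\Sigma$. Assume that for all $\xi,\xi'\in\Sigma$
\begin{equation}\label{wells}
G(\xi')\le G(\xi)+\tfrac12\bra S(\xi)+S(\xi'),\xi'-\xi\ket
+\tfrac k4|\xi-\xi'|^2-\tfrac1{4k}|S(\xi)-S(\xi')|^2 .
\end{equation}
Define
\[
\widetilde G(\xi)=\inf_{\xi'\in\Sigma}\Big\{G(\xi')+\bra S(\xi'),\xi-\xi'\ket+\tfrac k2|\xi-\xi'|^2\Big\}
+\tfrac k2|\xi|^2 .
\]
Then $\operatorname{conv}\widetilde G-\frac k2|\cdot|^2$ extends $G$, and its gradient is
$k$-Lipschitz and equals $S$ on $\Sigma$.

\begin{proof}[Verification of Example~\ref{ex:sharp}]
\emph{The flux.} Take $\mu=\mu(\gamma)$. By \eqref{choice} and \eqref{min}, the form
$U^-M^-+U^+M^+$ in degree $l$ vanishes on a vector $w_l=(1,a_l)$. Likewise the form
$W^-M^-+W^+M^+$ in degree $1$ vanishes on a vector $w_1=(1,a_1)$. The form
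$M^-+M^+=(1-k^2)v^2+a^2/\nu$ is positive definite, while $U^->U^+$ and $W^+>W^-$. Hence
$M^+(w_l)>0$ and $M^-(w_1)>0$. It follows that the pair
\[
\big(p^2M^-(w_j),\ q^2M^+(w_j)\big)
\]
is a positive multiple of $(-\nu_{l+1}-z,\ \nu_{l-1}+z)$ for $j=l$. For $j=1$, where $q=-\gamma$, it
is a positive multiple of $(2n+z,\ -z)$.

In each component of degree $j\in\{l,1\}$, take $(v,a)=c_je^{\gamma t}w_j$ and define $Du$ and
$\sigma$ by \eqref{parts}. Then $u$ is the map \eqref{uex}. The field $\sigma$ is homogeneous of degree
$\gamma$ and divergence free away from the origin. Since $\gamma>1-n/2$, we have $u\in H^1_\loc$ and
$\div\sigma=0$ on all of $\R^n$.

\smallskip
\emph{The two-point inequality.} Let $\mathbf V_j^\pm$ be the matrix field whose rows are the fields
$V^\pm$ of the components of $\mathbf Y_j$. Let $P_i$ be the Gegenbauer polynomial of degree $i$ for
$\Sph$, normalized by $P_i(1)=1$, so that $P_i'(1)=\nu_i/(n-1)$.

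The kernels $\bra\mathbf V_j^\pm(\omega),\mathbf V_j^\pm(\omega')\ket$, with any choice of the two
signs, are $O(n)$-invariant. So they depend only on $s=\bra\omega,\omega'\ket$, and they are spherical
harmonics in each variable. With equal signs the kernel is therefore a multiple of $P_{j\pm1}(s)$,
the factor being $N_j\int|V^\pm|^2\d\omega$. With opposite signs it vanishes.

Put $\tau=\sigma-Du$. For $x=|x|\omega$ and $y=|y|\omega'$ we conclude that
\begin{gather}
\label{symm}
\bra\tau(x),Du(y)\ket=\bra\tau(y),Du(x)\ket,\\
\nonumber
\bra\tau(x),\tau(y)\ket-k^2\bra Du(x),Du(y)\ket=|x|^\gamma|y|^\gamma h(s),
\end{gather}
where
\[
h=\sum_{j\in\{l,1\}}c_j^2N_j\big(p^2M^-(w_j)P_{j-1}+q^2M^+(w_j)P_{j+1}\big).
\]
By the previous step, we may choose $c_l,c_1>0$ so that
\[
h=\frac{(2n+z)P_0-zP_2}{2n}+\frac{(\nu_{l-1}+z)P_{l+1}-(\nu_{l+1}+z)P_{l-1}}{2(2l+n-2)} .
\]
Then $h(1)=1-1=0$ and $(n-1)h'(1)=-z+z=0$.

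For $l=2$, we insert $P_2=(ns^2-1)/(n-1)$ and $P_3=((n+2)s^3-3s)/(n-1)$ and find
\[
h(s)=\frac12(1-s)^2\left(s+2+\frac{z(1+s)}{n-1}\right).
\]
For $l=3$, $h$ is an even quartic with a double root at $1$ and a positive leading coefficient. So
it is a positive multiple of $(1-s^2)^2$. In both cases $h\ge0$ on $[-1,1]$. As $h(1)=0$,
\begin{equation}\label{twopoint}
|\tau(x)-\tau(y)|^2-k^2|Du(x)-Du(y)|^2=-2|x|^\gamma|y|^\gamma h(s)\le0 .
\end{equation}

\emph{The integrand.} Let $\Sigma=Du(\R^n\setminus\{0\})$. By \eqref{twopoint}, the formula
$S(Du(x))=\tau(x)$ defines a $k$-Lipschitz map on $\Sigma$. Put $G(\xi)=\frac12\bra S(\xi),\xi\ket$.
By \eqref{symm},
\[
G(\xi')-G(\xi)-\tfrac12\bra S(\xi)+S(\xi'),\xi'-\xi\ket
=\tfrac12\big(\bra S(\xi'),\xi\ket-\bra S(\xi),\xi'\ket\big)=0 .
\]
So \eqref{wells} reduces to \eqref{twopoint}. We denote the extension again by $G$. Then
$F=\frac12|\cdot|^2+G$ satisfies \eqref{convex} with $\lambda=1-k$ and $\Lambda=1+k$, and
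$DF(Du)=\sigma$. By convexity, $u$ is a local minimizer.

\smallskip
\emph{Smooth integrands.} Let $\gamma<0$, so that $n\ge3$. The group $O(n)$ acts orthogonally on
$\R^{N\times n}$, and $Du$ and $\tau$ are equivariant. The extension formula shows that $G$ is
invariant and positively homogeneous of degree two. With a radial mollifier $\varphi$ and small
$\delta>0$, set
\[
G_\delta(\xi)=\int G(\xi+\delta|\xi|\xi')\varphi(\xi')\d\xi' .
\]
This function is invariant, homogeneous of degree two, and smooth away from $0$. It satisfies
$\|D^2G_\delta\|\le k+C\delta$ and $|DG_\delta-DG|\le C\delta|\xi|$.

An equivariant map from $\Sph$ to $\R^{N\times n}$ is determined by its value at a pole, and this
value is fixed by $O(n-1)$. Under $O(n-1)$, the harmonics of degree $j$ split into those of degrees
$0,\dots,j$, each occurring once, while $\R^n$ splits into degrees $0$ and $1$. So the equivariant maps
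form a space of dimension four, spanned by $\mathbf V_l^\pm$ and $\mathbf V_1^\pm$.

The ranges of these four fields span mutually orthogonal subspaces, because the mixed kernels
vanish. Each field occurs in $Du$ with a nonzero coefficient, because $p,q\neq0$. On $\Sph$, the map
$DG_\delta(Du)-\tau$ is equivariant and of size $O(\delta)$. We can therefore cancel it by adding to
$G_\delta$ suitable $O(\delta)$ multiples of the squared norms of the projections onto the four
subspaces. By homogeneity, we then have $DG_\delta(Du)=\tau$ on $\R^n\setminus\{0\}$.

Finally, let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on
$[0,\infty)$. The integrand
\[
F_\delta(\xi)=\tfrac12|\xi|^2+\chi(\delta\log|\xi|)\,G_\delta(\xi)
\]
is smooth and satisfies $\|D^2F_\delta-I\|\le k+C\delta$. Near the origin $|Du|>1$, so
$DF_\delta(Du)=\sigma$ there. It remains to take $\delta$ small.
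\end{proof}

\begin{proof}[Proof of the corollaries and of \eqref{asympt}]
Let $n\ge5$. If $L<L_n$, then $\alpha>-1$ and Theorem~\ref{thm:main} applies. If $L=L_n$, then
$\alpha=-1$, and \eqref{uex} is a nonconstant map homogeneous of degree zero. If $L>L_n$, choose a ratio
strictly between $L_n$ and $L$. For this ratio, Lemma~\ref{lem:psi} gives
$\psi_l(-1)<b_l^2<\psi_l(1-n/2)$ for some $l\in\{2,3\}$. So Example~\ref{ex:sharp} applies with some
$\gamma<-1$. This proves Corollary~\ref{cor:cont}.

Let $n=2$. Then $\alpha>0$ and $b_1=b_2=b$. By part (b) of the proof of Lemma~\ref{lem:modes},
$\alpha$ is the root of $\psi_2=b^2$, that is,
\[
b^2\left(\frac{3+\alpha}{1-\alpha}\right)^2=\frac{9+z(\alpha)}{1+z(\alpha)} .
\]
This is the equation in Corollary~\ref{cor:plane}. Its right-hand side is less than $9$, so
$\alpha<3(1-b)/(3+b)=3/(2\sqrt L+1)$. Example~\ref{ex:sharp} has $N=4$, and we may add zero components.

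Finally let $n\le4$. By \eqref{K} and \eqref{critical},
\[
n-2+2\alpha=H\min_{l=2,3}\frac{pq\sqrt g+\theta\alpha^2/H}{\rho},
\]
and $\theta/H$ is the value of $\sqrt{W^-W^+/(n-1)}$ for $l=1$. The minimum stays bounded as
$L\to\infty$, and $H\sqrt L\to2$. Hence $\alpha\to1-n/2$ and $\mu(\alpha)\to1$, and \eqref{asympt} holds with
\[
\kappa_n=\min_{l=2,3}\frac1{\nu_l-n+1}
\left(\frac{(l+n/2)^2(l+n/2-2)^2}{\sqrt{\nu_l}}+\frac{(n^2-4)^2}{16\sqrt{n-1}}\right).
\]
For $n=4$, the values at $l=2$ and $l=3$ are approximately $5.565$ and $5.274$.
\end{proof}

\end{document}
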